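\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{A short proof of the Grothendieck--Serre conjecture
for regular semi-local rings containing a field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Panin's theorem that a generically trivial
principal bundle under a reductive group scheme over a regular semi-local
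domain containing a finite field is trivial. The same argument covers rings
containing any field. The main idea is to use weak approximation to make a
rational section of the bundle constant modulo the Jacobson radical. A
regular section is then obtained from a factorization of matrices, which
follows from Nakayama's lemma. The proof needs no Bertini theorem, no
patching of bundles, no reduction to simply connected groups, and no result
on principal bundles over the projective line.
\end{abstract}

\section{Main results}\label{s:main}

A group scheme is called \emph{reductive} if it is smooth and affine over
its base and its geometric fibres are connected reductive groups.
Grothendieck and Serre conjectured that a principal bundle under such a
group scheme over a regular local ring has a section as soon as it has a
rational section. Fedorov and Panin \cite{FP} proved this for rings
containing an infinite field, and Panin \cite{Pan} for rings containing a
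finite field. Our purpose is a simpler proof of Panin's theorem. It uses no
known case of the conjecture, and it gives the theorem of Fedorov and Panin
as well.

\begin{thm}\label{t:main}
Let $R$ be a regular semi-local domain that contains a field, finite or
infinite. Write $K$ for the fraction field of $R$. For every reductive
$R$-group scheme $\bG$, the kernel of
\[
 H^1_{\et}(R,\bG)\to H^1_{\et}(K,\bG)
\]
is trivial.
\end{thm}

\begin{cor}
The map in Theorem~\ref{t:main} is injective.
\end{cor}

\begin{proof}
If $E_1$ and $E_2$ are principal $\bG$-bundles that become isomorphic over
$K$, apply the theorem to the reductive group scheme $\Aut(E_1)$ and its
principal bundle $\Iso(E_1,E_2)$.
\end{proof}

By a \emph{pointed family} over a Noetherian affine scheme $X$ we mean a
triple $(W,W^\circ,w)$ in which
\begin{itemize}
\item[(i)] $W$ is a flat projective $X$-scheme whose fibres are
geometrically normal and all of the same pure dimension $r$;
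\item[(ii)] $W^\circ\subset W$ is an open subscheme, dense in every fibre;
\item[(iii)] $w\colon X\to W$ is a section along which $W$ is smooth over $X$.
\end{itemize}
The section is not required to lie in $W^\circ$. Pointed families are stable
under base change. Theorem~\ref{t:main} will be deduced from the next two
results.

\begin{thm}\label{t:family}
Let $X$ be an irreducible smooth affine scheme over a perfect field $k$, let
$\bG$ be a reductive $X$-group scheme, and let $E$ be a generically trivial
principal $\bG$-bundle over $X$. Then there are a pointed family
$(W,W^\circ,w)$ over $X$ and an $X$-morphism $W^\circ\to E$.
\end{thm}

\begin{thm}\label{t:point}
Let $A$ be a regular semi-local domain whose maximal ideals have finite
residue fields, and put $U=\Spec A$. Let $\bG$ be a reductive $U$-group
scheme, $E$ a principal $\bG$-bundle over $U$, and $(W,W^\circ,w)$ a pointed
family over $U$. If there is a $U$-morphism $W^\circ\to E$, then $E$ is
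trivial.
\end{thm}

Theorem~\ref{t:point} resembles the Lang--Nishimura lemma, although its
target $E$ is affine rather than proper. Its proof rests on the following
form of weak approximation.

\begin{thm}\label{t:lift}
Let $S$ be a regular semi-local ring whose maximal ideals have infinite
residue fields $\kappa_1,\dots,\kappa_l$, and let $\bG$ be a reductive
$S$-group scheme. Suppose that each $\bG_{\kappa_i}$ comes by base change
from a reductive group over a finite subfield of $\kappa_i$. Then
$\bG(S)\to\prod_i\bG(\kappa_i)$ is surjective.
\end{thm}

We prove Theorem~\ref{t:lift} in Section~\ref{s:lift}.
Section~\ref{s:lemmas} contains three lemmas in which $\bG$ plays no role.
Theorems~\ref{t:point}, \ref{t:family} and~\ref{t:main} are proved in
Sections~\ref{s:point}, \ref{s:family} and~\ref{s:end}.

Here is the method in outline. The pair $(\bG,E)$ is a twisted form of a
constant pair, so it is described by a principal bundle $P\to X$ under an
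algebraic $k$-group. We compactify the variety $P$ equivariantly and twist
the compactification by $P$ itself. This is $W$, and the diagonal is $w$. A
rational section of $E$ gives a morphism $\sigma\colon W^\circ\to E$. After
passing to a semi-local base, we use Theorem~\ref{t:lift} to make $\sigma$
\emph{constant on the closed fibres}. This creates new poles, but they do no
harm, because $W$ is projective and no curve has been chosen yet. Only then
do we restrict $\sigma$ to a curve through $w$. There $\sigma$ is a matrix
congruent to the identity, so it is the product of a regular part and a
polar part. The value of the regular part at $w$ is a section of $E$.

Let us compare this with earlier proofs; the history is surveyed in
\cite{Ces}. The original argument was shortened by Fedorov \cite{Fed}, and
the most economical version known to us is contained in the work of
\v{C}esnavi\v{c}ius and Fedorov \cite{CF}. These proofs have two halves. The
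first fibres $X$ into curves by means of Bertini theorems, makes the group
scheme constant along a relative curve, and produces a bundle over
$\mathbb P^1_U$ by patching. The second shows that this bundle is trivial
along the zero section, given that it is trivial at infinity; see \cite{PS}
and \cite[Theorem~3.5]{CF} for the general statement. The difficulty of the
second half is that the bundle may be non-trivial on the closed fibres. To
repair it one brings in simply connected groups, the theory of bundles on
the projective line over a field, an auxiliary subscheme over which the
group is isotropic, and the structure of its loop group. Liu's recent proof
for unramified regular local rings \cite{Liu} takes both halves from
\cite{CF} as inputs. In our argument there is nothing to repair on the
closed fibres, so this theory is not needed. The fibration of $X$ and the
separate step that makes the group constant disappear too.

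Several of our devices are borrowed. Approximation through maximal tori is
Harder's idea \cite{Har}. Lemma~\ref{l:torus} follows the method of
Colliot-Th\'el\`ene and Sansuc \cite[\S8]{CTS87}, and Lemma~\ref{l:tori} is
known from \cite[Exp.~XIV]{SGA3} and \cite[\S3]{Guo}. Schemes of
isomorphisms were used to make objects constant along a curve in \cite{OP}
and \cite{PSV}. Adding $p$-th powers to equations, as in
Lemma~\ref{l:curve}, is familiar from \cite{Poo} and \cite{Ked}. The covering
in Lemma~\ref{l:coord} is a version of Panin's remedy for the shortage of
points on the affine line over a finite field. Lemma~\ref{l:factor} is a
Birkhoff factorization in the algebraic style of \cite{Atk}. Together with
the last step of Section~\ref{s:point}, it is a matrix form of the
Horrocks-type statement \cite[Proposition~9.6]{PSV}. All these steps are
proved below. What we believe to be new is the passage through
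Theorems~\ref{t:family} and~\ref{t:point}, and the use of
Theorem~\ref{t:lift} to normalize $\sigma$.

Besides standard algebraic geometry and the basic structure of reductive
group schemes \cite{SGA3}, we use the following published results.
\begin{itemize}
\item[(A)] A regular ring containing a perfect field $k$ is a filtered
colimit of smooth $k$-algebras (Popescu; see \cite[Tag~07GC]{SP}).
\item[(B)] A reductive group over a finite field has a Borel subgroup, and
all its principal bundles over that field are trivial (Lang; see
\cite[\S16]{Bor}).
\item[(C)] A reductive group scheme $\bG$ over a regular semi-local domain
is a closed subgroup of some $\GL_n$ \cite[Corollary~3.2]{Tho}, and the
quotient $\GL_n/\bG$ is an affine scheme
\cite[Theorems~9.4.1 and~9.7.5]{Alp}.
\item[(D)] Let $\Gamma$ be a finite group. Every $\Gamma$-lattice $M$ fits
into an exact sequence of lattices $0\to M\to M'\to M''\to0$ in which $M'$
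is a permutation lattice and $M''$ is \emph{flasque}, that is,
$\widehat H^{-1}(\Gamma',M'')=0$ for all subgroups $\Gamma'\subset\Gamma$
\cite[\S1]{CTS77}. A flasque lattice over a cyclic group is a direct summand
of a permutation lattice \cite[Theorem~1.5]{EM}.
\end{itemize}
Groups act on principal bundles from the right.

\section{Proof of Theorem~\ref{t:lift}}\label{s:lift}

The ring $S$ is a finite product of domains, so we assume that it is a
domain.

\begin{lem}\label{l:torus}
Let $T$ be an $S$-torus such that each $T_{\kappa_i}$ is split by a cyclic
extension of $\kappa_i$. Then $T(S)\to\prod_iT(\kappa_i)$ is surjective.
\end{lem}

\begin{proof}
Since $S$ is normal, $T$ is split by a connected finite \'etale Galois
covering \cite[Exp.~X, 5.16]{SGA3}. We may assume that its Galois group
$\Gamma$ acts faithfully on the character lattice of $T$. Then the image in
$\Gamma$ of the absolute Galois group of each $\kappa_i$ is cyclic. By~(D)
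there is an exact sequence of $S$-tori
\[
 1\to T''\to T'\to T\to1
\]
in which $T'=\mathrm R_{S'/S}\mathbb G_m$ for a finite \'etale $S$-algebra
$S'$, and each $T''_{\kappa_i}$ is a direct factor of a quasi-trivial torus.
By Hilbert's Theorem~90, $H^1(\kappa_i,T'')=0$, so
$T'(\kappa_i)\to T(\kappa_i)$ is surjective. The map
$T'(S)\to\prod_iT'(\kappa_i)$ is surjective as well, because the kernel of
the surjection $S'\to\prod_iS'\otimes_S\kappa_i$ lies in the Jacobson
radical of $S'$.
\end{proof}

\begin{lem}\label{l:tori}
Any maximal tori $T_i\subset\bG_{\kappa_i}$, $1\le i\le l$, are the closed
fibres of one maximal torus of $\bG$.
\end{lem}

\begin{proof}
The maximal tori of $\bG$ correspond bijectively to those of its adjoint
group, so we assume that $\bG$ is adjoint. View $\fg=\Lie\bG$ as an affine
space over $S$. Let $Y$ be the scheme of pairs $(T,x)$, where $T$ is a
maximal torus, $x\in\ft=\Lie T$, and $\ad x$ is invertible on $\fg/\ft$. It
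is open in a vector bundle over the smooth scheme of maximal tori, and it
has the same relative dimension as $\fg$.

Consider the projection $Y\to\fg$ on a geometric fibre. The image of its
differential at $(T,x)$ contains $\ft+[\fg,x]=\fg$, so it is \'etale. It is
also injective: the centralizer of $x$ contains $T$ and has Lie algebra
$\ft$, so its identity component is $T$. Hence $Y\to\fg$ is an open
immersion.

In an adjoint group every root belongs to a basis of the character lattice,
so its differential is non-zero. As $\kappa_i$ is infinite, some
$x_i\in\Lie T_i$ is killed by none of these differentials, which means that
$(T_i,x_i)\in Y(\kappa_i)$. Lift the $x_i$ to an element $x\in\fg(S)$. The
section $x$ lies in the open subscheme $Y$ at all closed points, hence
everywhere. This gives the required torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lift}]
Let $\kappa$ be one of the $\kappa_i$. By (B), the group $\bG_\kappa$ has
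opposite Borel subgroups $TV^+$ and $TV^-$, where the maximal torus $T$ and
the unipotent radicals $V^\pm$ are defined over a finite field. In
particular $T$ is split by a cyclic extension of $\kappa$. We claim that the
conjugates of $T(\kappa)$ generate $\bG(\kappa)$.

Since $\kappa$ is infinite, $T(\kappa)$ is dense in $T$. Choose
$\tau\in T(\kappa)$ with $\alpha(\tau)\ne1$ for every root $\alpha$. The map
\[
 v\mapsto (v\tau v^{-1})\,\tau^{-1}
\]
is an automorphism of the variety $V^\pm$. Indeed, on the successive
quotients of the central filtration by heights of roots it is linear, with
eigenvalues $1-\alpha(\tau)$. So the conjugates of $T(\kappa)$ generate a
subgroup containing $V^\pm(\kappa)$, and hence all $\kappa$-points of the
big cell $\Omega=V^-TV^+$. Now let $g\in\bG(\kappa)$. The open set
$g^{-1}\Omega\cap\Omega$ is non-empty and stable under right multiplication
by $TV^+$, so it meets $V^-$. As $V^-$ is an affine space, there is
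$v\in V^-(\kappa)$ with $gv\in\Omega(\kappa)$. The claim follows.

Thus $\prod_i\bG(\kappa_i)$ is generated by subgroups
$\prod_iT_i(\kappa_i)$, where the $T_i$ are maximal tori split by cyclic
extensions. By Lemmas~\ref{l:tori} and~\ref{l:torus}, each of these
subgroups lies in the image of $\bG(S)$.
\end{proof}

\section{Three useful lemmas}\label{s:lemmas}

Let $A$ and $U$ be as in Theorem~\ref{t:point}, and let $J$ be the Jacobson
radical of $A$. For a $U$-scheme $W$ we write $W_0=W\otimes_AA/J$ for the
disjoint union of its closed fibres.

A \emph{curve germ} is a triple $(B,f,\varepsilon)$, where $B$ is a flat
Noetherian semi-local $A$-algebra, $f$ lies in the Jacobson radical of $B$,
and $\varepsilon\colon B\to A$ is an $A$-algebra homomorphism, such that
\begin{itemize}
\item[(i)] $B/fB$ is a finite $A$-module;
\item[(ii)] the localizations of $B/JB$ at its maximal ideals are discrete
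valuation rings.
\end{itemize}
By (i), every maximal ideal of $B$ contains $J$ and has a finite residue
field, and $f$ is non-zero in each of the rings in (ii). By the local
criterion of flatness \cite[Corollary to Theorem~22.5]{Mat}, $f$ is not a
zero divisor in $B$, and $B/fB$ is flat, hence free, over $A$.

\begin{lem}\label{l:curve}
Let $(W,W^\circ,w)$ be a pointed family over $U$ with $r\ge1$. Then there
are a curve germ $(B,f,\varepsilon)$ and a $U$-morphism
$\Spec B[1/f]\to W^\circ$.
\end{lem}

\begin{proof}
Fix a very ample sheaf $\cO(1)$ on $W$. For $e>0$, call a global section of
$\cO(e)$ a \emph{form} of degree $e$. Serre's vanishing theorem gives the
following.
\begin{itemize}
\item[$(*)$] Given a closed subscheme of $W$ and finitely many closed points
outside it, for all large $e$ there is a form of degree $e$ that vanishes on
the subscheme and takes any prescribed values at the points.
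\end{itemize}
Choose a form that vanishes on $(W-W^\circ)\cup w(U)$ but on no irreducible
component of $W_0$, and let $Z$ be its zero scheme. Then $Z_0$ has pure
dimension $r-1$. Being geometrically normal, $W_0$ is smooth at the generic
points of $Z_0$. So there is a finite set $\Sigma\subset Z_0$ of closed
points, all smooth on $W_0$, that contains the closed points of $w(U)$ and
meets every irreducible component of $Z_0$.

Choose a form $h$ with no zero on $\Sigma$. The affine open subscheme
$W_h=\{h\ne0\}$ contains $w(U)$. By the Chinese remainder theorem there are
$x_1,\dots,x_{r-1}\in\cO(W_h)$ whose differentials relative to $U$ are
linearly independent at each point of $\Sigma$. Subtracting $w^*(x_i)\in A$
from $x_i$, we make these functions vanish on $w(U)$. Let $D_0\subset Z_0$
be the closed set of points where $h$ vanishes, or $W_0$ is not smooth, or
the $dx_i$ are dependent. It misses $\Sigma$. Hence it misses $w(U)$, and
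$\dim D_0\le r-2$; here a set of negative dimension is empty.

Let $p$ be the product of the characteristics of the residue fields of
$A/J$. For $i=1,\dots,r-1$ we define inductively
\[
 h_i=h^{pe_i}x_i+g_i^{\,p},\qquad D_i=D_{i-1}\cap\{h_i=0\},
\]
as follows. Pick a closed point on each irreducible component of $D_{i-1}$.
For large $e_i$ the section $h^{pe_i}x_i$ extends to a form on $W$; fix an
extension. By $(*)$, for large $e_i$ there is a form $g_i$ of degree
$e_i\deg h$ that vanishes on $w(U)$ and, among the picked points, is
non-zero at exactly those where $h^{pe_i}x_i$ is zero. Then $h_i$ vanishes
on $w(U)$ and at none of the picked points. Thus $\dim D_i\le r-2-i$, and
$D_{r-1}$ is empty.

Let $C=\{h_1=\dots=h_{r-1}=0\}\subset W$. It contains $w(U)$ and misses
$D_0$. The proper $U$-scheme $C\cap Z\cap\{h=0\}$ has empty closed fibres,
so it is empty. Therefore $C\cap Z$ is both affine and proper over $U$,
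hence finite. In $W_h$ the scheme $C$ is given by the functions
$x_i+(g_i/h^{e_i})^p$, whose differentials on $W_0$ are the $dx_i$. The
closed points of $C\cap Z$ lie in $Z_0-D_0$. At these points the flat
$U$-scheme $W$ is smooth, and by the Jacobian criterion $C$ is smooth of
relative dimension one over $U$.

Let $B$ be the semi-local ring of $C\cap W_h$ at these points, and let
$f\in B$ be an equation of $Z$. Then $B/fB=\cO(C\cap Z)$. The closed points
of $w(U)$ lie in $C\cap Z$, so $w$ defines $\varepsilon\colon B\to A$. This
is a curve germ, and $\Spec B[1/f]$ maps to $W-Z\subset W^\circ$.
\end{proof}

A \emph{module of polar parts} for a curve germ $(B,f,\varepsilon)$ is an
$A$-submodule $N\subset B[1/f]$ such that
\[
 B[1/f]=B\oplus N\qquad\text{and}\qquad N\cdot N\subset N.
\]

\begin{lem}\label{l:coord}
For every curve germ $(B,f,\varepsilon)$ there is a curve germ
$(B',f,\varepsilon')$, with $B'$ finite \'etale over $B$, that has a module
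of polar parts.
\end{lem}

\begin{proof}
Let $m$ be the number of maximal ideals of $B$. Choose $d\ge3$ so large
that, over each residue field of $A/J$, there are at least $m$ monic
irreducible polynomials of every degree $\ge d-1$. Put $I=\ker\varepsilon$.
Over each maximal ideal of $A$ there is exactly one maximal ideal of $B$
containing $I$. By the Chinese remainder theorem there is a monic
$F\in B[y]$ of degree $d$, with $F(0)\in I$, whose reduction modulo a
maximal ideal $\mathfrak n$ is irreducible if $I\not\subset\mathfrak n$, and
is $y$ times an irreducible polynomial if $I\subset\mathfrak n$. These
reductions are separable, so $B'=B[y]/(F)$ is finite \'etale over $B$.
Extend $\varepsilon$ by $\varepsilon'(y)=0$. Then $(B',f,\varepsilon')$ is a
curve germ.

Let $k$ be a residue field of $A/J$. By (ii), the finite $k$-algebra
$(B'/f^2B')\otimes_Ak$ is a product of algebras $k_j[\pi]/(\pi^{e_j})$ with
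finite fields $k_j$. One of the $k_j$ is $k$. There are at most $m$ others,
and they have degree $\ge d-1$ over $k$. So there are \emph{distinct} monic
irreducible $q_j\in k[t]$ with $k[t]/(q_j)\cong k_j$, and our algebra is
isomorphic to $k[t]/(\prod_jq_j^{e_j})$. By the Chinese remainder theorem
and Nakayama's lemma, a single element $s\in B'$ generates the $A$-algebra
$B'/f^2B'$.

Let $g\in A[t]$ be the characteristic polynomial of $s$ on $B'/fB'$. The map
$A[t]/(g)\to B'/fB'$, $t\mapsto s$, is a surjection of free $A$-modules of
equal rank, hence an isomorphism. Write $f\equiv a(s)$ modulo $f^2$, with
$a\in A[t]$. Then $g$ divides $a$, so $fB'=g(s)B'+f^2B'$, and Nakayama's
lemma gives $fB'=g(s)B'$. Since $g$ and $g(s)$ are not zero divisors,
induction on $j$ shows that $A[t]/(g^j)\to B'/g(s)^jB'$ is bijective for all
$j$. Hence
\[
 A[t,1/g]\,/\,A[t]\ \xrightarrow{\ \sim\ }\ B'[1/f]\,/\,B'.
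\]
The proper fractions $a/g^j$, with $\deg a<j\deg g$, form a complement to
$A[t]$ in $A[t,1/g]$ that is closed under multiplication. Its image in
$B'[1/f]$ is a module of polar parts.
\end{proof}

If $N$ is a module of polar parts, then $A\oplus N$ is a subring of
$B[1/f]$. It has $N$ as an ideal, and its intersection with $B$ is $A$.

\begin{lem}\label{l:factor}
Let $(B,f,\varepsilon)$ be a curve germ with a module of polar parts $N$,
and put $L=B[1/f]$. Every $\sigma\in\GL_n(L)$ with $\sigma\equiv1$ modulo
$JL$ can be written as
\[
 \sigma=\beta\omega,\qquad \beta\in\GL_n(B),\quad
 \omega\in\GL_n(A\oplus N),\quad \omega\equiv1\bmod N.
\]
\end{lem}

\begin{proof}
Consider the $A$-module
\[
 M=\mathrm M_n(L)\big/\bigl(\sigma^{-1}\mathrm M_n(B)+\mathrm M_n(N)\bigr).
\]
The map $\mathrm M_n(B)\to M$ is surjective, and it kills
$f^j\mathrm M_n(B)$ once $f^j\sigma\in\mathrm M_n(B)$. So $M$ is finitely
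generated. Moreover $M=JM$, because $b\equiv\sigma^{-1}b$ modulo $JL$ for
all $b\in\mathrm M_n(B)$. By Nakayama's lemma $M=0$. The same argument
applies with $\mathrm M_n(B)\sigma$ in place of $\sigma^{-1}\mathrm M_n(B)$.
Decomposing the identity matrix in these two ways, we find
$\beta,\beta'\in\mathrm M_n(B)$ and $\nu,\nu'\in\mathrm M_n(N)$ with
\[
 \sigma^{-1}\beta=1+\nu,\qquad \beta'\sigma=1+\nu'.
\]
The matrix $\beta'\beta-1=(1+\nu')(1+\nu)-1$ has entries in $B\cap N=0$.
Hence $\beta$ is invertible over $B$, the matrix $\omega=1+\nu'$ is
invertible over $A\oplus N$, and $\sigma=\beta\omega$.
\end{proof}

\section{Proof of Theorem~\ref{t:point}}\label{s:point}

\begin{proof}
Let $\sigma\colon W^\circ\to E$ be the given morphism. If $r=0$, then
$W^\circ$ contains $W_0$, hence $w(U)$, and $\sigma\circ w$ is a section of
$E$. Assume that $r\ge1$. By (B) there is a point $\bar e\in E(A/J)$.

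\emph{Step 1: making $\sigma$ constant on the closed fibres.}
Let $S$ be the semi-local ring of $W$ at the generic points of $W_0$. It is
regular, since $W$ is smooth over $U$ at these points. The residue fields
$\kappa_i$ of its maximal ideals are the function fields of the components
of $W_0$. They are infinite, and each $\bG_{\kappa_i}$ comes from a closed
fibre of $\bG$, which is a group over a finite field. The points of
$E(\kappa_i)$ given by $\sigma$ and by $\bar e$ differ by an element of
$\bG(\kappa_i)$. So Theorem~\ref{t:lift} provides $\gamma\in\bG(S)$ with
$\sigma\gamma=\bar e$ in $E(\kappa_i)$ for all $i$.

Shrink $W^\circ$ around the generic points of $W_0$ so that $\gamma$ is
defined on it. It stays dense in every fibre, by upper semicontinuity of the
fibre dimension of the proper $U$-scheme $W-W^\circ$. Replace $\sigma$ by
$\sigma\gamma$. As $W_0$ is reduced and $E$ is separated, the restriction of
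$\sigma$ to $W^\circ\cap W_0$ is now the constant map $\bar e$.

\emph{Step 2: passing to a curve.}
Lemmas~\ref{l:curve} and~\ref{l:coord} give a curve germ
$(B,f,\varepsilon)$ with a module of polar parts $N$, and a $U$-morphism
$\Spec L\to W^\circ$, where $L=B[1/f]$. Pulling back, we obtain a point
$\sigma\in E(L)$ that is congruent to $\bar e$ modulo $JL$.

\emph{Step 3: removing the polar part.}
By (C) we have $\bG\subset\GL_n$ with affine quotient $Q=\GL_n/\bG$. Let
$o\in Q(A)$ be the image of the identity. The principal $\GL_n$-bundle
induced by $E$ is trivial, since $A$ is semi-local. A trivialization
identifies $E$ with the fibre of $\GL_n\to Q$ over a point $q\in Q(A)$:
\[
 E=\{g\in\GL_n : g\cdot o=q\}.
\]
The map $\GL_n(A)\to\GL_n(A/J)$ is surjective, so after a left translation
we may assume that $\bar e=1$. Then Lemma~\ref{l:factor} applies to
$\sigma$. Write $\sigma=\beta\omega$ as in that lemma. The equation
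$\sigma\cdot o=q$ becomes
\[
 \omega\cdot o=\beta^{-1}\cdot q\quad\text{in }Q(L).
\]
The left side lies in $Q(A\oplus N)$ and the right side in $Q(B)$. Since $Q$
is affine and $(A\oplus N)\cap B=A$, this point lies in $Q(A)$. Reducing the
left side modulo $N$ shows that it equals $o$. Thus $\beta\cdot o=q$, that
is, $\beta\in E(B)$. Now $\varepsilon(\beta)\in E(A)$ is a section of $E$.
\end{proof}

\section{Proof of Theorem~\ref{t:family}}\label{s:family}

\begin{proof}
Choose a section $s$ of $E$ over a dense open subscheme $X^\circ\subset X$.

\emph{Step 1: a principal bundle under a constant group.}
Let $G_0$ be the split reductive $k$-group of the same type as $\bG$. The
group scheme $\Aut(G_0)$ is an extension of a constant group $\Out(G_0)$ by
the adjoint group $G_0^{\rm ad}$, and $\Iso(G_{0,X},\bG)$ is a principal
$\Aut(G_0)$-bundle over $X$ \cite[Exp.~XXIV, \S1]{SGA3}. Its quotient by
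$G_0^{\rm ad}$ is a principal $\Out(G_0)$-bundle. Since $X$ is normal, a
connected component $X'$ of this quotient is finite over $X$
\cite[Exp.~X, \S5]{SGA3}. Thus $X'$ is a principal bundle under its
stabilizer, a finite subgroup $\Gamma\subset\Out(G_0)$. Let
$H_1\subset\Aut(G_0)$ be the preimage of $\Gamma$, and
$P_1\subset\Iso(G_{0,X},\bG)$ the preimage of $X'$. Put
\[
 H=G_0\rtimes H_1,\qquad P=E\times_XP_1.
\]
Then $H$ is a smooth affine $k$-group, and the rule
$(e,\varphi)(g,a)=(e\varphi(g),\varphi\circ a)$ makes $P$ a principal
$H$-bundle over $X$. In particular $P$ is a smooth affine $k$-scheme of pure
dimension. The preimage $P^\circ$ of $X^\circ$ is dense in $P$.

A point $p=(e,\varphi)$ of $P$ over a point $x$ of $X$, with values in any
$k$-scheme, defines an isomorphism of schemes
\[
 \iota_p\colon G_0\to E_x,\qquad z\mapsto e\varphi(z).
\]
If $h=(g,a)\in H$ acts on $G_0$ by $z\mapsto g\,a(z)$, then
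$\iota_{ph}=\iota_p\circ h$.

\emph{Step 2: a compactification.}
The algebra $k[P]$ is generated by a finite-dimensional $H$-stable subspace.
So $P$ embeds equivariantly as a closed subscheme of a linear representation
$V$ of $H$. Let $\overline P$ be the normalization of the closure of $P$ in
the projective completion of $V$. It is projective, contains $P$ as a dense
open subscheme, and is geometrically normal because $k$ is perfect.
Normalization commutes with smooth base change, so the action of $H$ extends
to $\overline P$. The pullback of $\cO(1)$ to $\overline P$ is ample and
$H$-linearized.

\emph{Step 3: the twist.}
Let $H$ act diagonally, and put
\[
 W=(P\times_k\overline P)/H,\qquad W^\circ=(P\times_kP^\circ)/H,
\]
viewed over $X=P/H$ through the \emph{first} factor. By descent with an
ample sheaf \cite[Exp.~VIII, 7.8]{SGA1}, $W$ is a projective $X$-scheme.
\'Etale locally on $X$, the inclusions
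$W^\circ\subset(P\times_kP)/H\subset W$ are the product of $X$ with
$P^\circ\subset P\subset\overline P$. The diagonal of $P$ defines a section
$w$ of the smooth $X$-scheme $(P\times_kP)/H$. Hence $(W,W^\circ,w)$ is a
pointed family.

Finally, consider the morphism
\[
 P\times_kP^\circ\to E,\qquad
 (p',p)\mapsto\iota_{p'}\bigl(\iota_p^{-1}(s(x))\bigr),
\]
where $x\in X^\circ$ is the image of $p$. Its value lies over the image of
$p'$ in $X$. It is $H$-invariant, because
$\iota_{p'h}\circ\iota_{ph}^{-1}=\iota_{p'}\circ\iota_p^{-1}$. So it
descends to an $X$-morphism $W^\circ\to E$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:end}

\begin{proof}
Let $k\subset R$ be the prime field, and let $E$ be a principal $\bG$-bundle
that is trivial over $K$. It has a section over $R[1/c]$ for some non-zero
$c\in R$. By (A), the group $\bG$, the bundle $E$, the element $c$ and this
section are pulled back along a morphism $\Spec R\to X$, where $X$ is a
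smooth affine $k$-scheme. We keep the same letters for the objects over $X$,
and we replace $X$ by the connected component that receives $\Spec R$. Then
$X$ is irreducible and $c\ne0$ on $X$, so $E$ is generically trivial.
Theorem~\ref{t:family} gives a pointed family $(W,W^\circ,w)$ over $X$ and
an $X$-morphism $W^\circ\to E$.

If $k$ is finite, then $X$ is a regular integral affine scheme of finite
type over $\mathbb Z$. If $k=\mathbb Q$, we reach the same situation by
spreading out \cite[\S\S8, 9, 11, 17]{EGA}. Namely, $X$ has a smooth
integral affine model over some $\mathbb Z[1/d]$, and $\bG$, $E$, the triple
$(W,W^\circ,w)$ and the morphism $W^\circ\to E$ extend to it, with $W$ flat,
projective, and smooth along $w$. The conditions on the fibres of a pointed
family are constructible on the base and hold over $\mathbb Q$, so they hold
everywhere after finitely many more primes are inverted. We replace $X$ by
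this model.

For each closed point of $\Spec R$, choose a closed point of $X$ in the
closure of its image. Let $A$ be the semi-local ring of $X$ at the chosen
points. It is a regular domain, and its maximal ideals have finite residue
fields. A function on $X$ that vanishes at none of the chosen points becomes
a unit in $R$, so $\Spec R\to X$ factors through $\Spec A$. By
Theorem~\ref{t:point} the bundle $E$ is trivial over $A$, and therefore
over~$R$.
\end{proof}

\end{document}
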